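\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bM}{\mathbf{M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Coregularity zero in positive characteristic]{Index of coregularity zero Calabi--Yau pairs in positive characteristic}
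\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a projective pair of coregularity $0$ and Weil index $\lambda$ over a perfect field, with $K_X+B\equiv 0$. We prove that $\lcm(\lambda,2)(K_X+B)\sim 0$ in every dimension and in every characteristic other than $2$, including those that divide $\lambda$. In characteristic $0$ this bound is due to Filipazzi, Mauri, and Moraga. In characteristic $2$ no bound independent of the dimension exists: for all $\lambda\geq 1$ and $n\geq 2$, we construct an $n$-dimensional example of index $2^{n-1}\lambda$. The proofs use the Cartier operator and Newton--Okounkov cones in place of resolution of singularities, vanishing theorems, and the minimal model program.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \emph{Calabi--Yau pair} over a perfect field $k$ we mean a normal projective variety $X$ with an effective $\qq$-divisor $B$ such that $K_X+B$ is $\qq$-Cartier and numerically trivial. The pair has \emph{coregularity $0$} if, near some smooth point of some birational model, the crepant boundary consists of $\dim X$ reduced components crossing transversally. We call such a point a \emph{corner}; see Definition~\ref{def:corner}. The \emph{Weil index} is the least $\lambda>0$ for which $\lambda B$ is integral. The \emph{index} is the least $m>0$ with $m(K_X+B)\sim 0$, if there is one. It is a multiple of $\lambda$.

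This article determines the characteristics in which the index of such a pair is bounded in terms of $\lambda$.

\subsection{Index conjecture}
The index conjecture predicts that the index of a log canonical Calabi--Yau pair is bounded in terms of its dimension and coefficients. In characteristic $0$ and coregularity $0$, Filipazzi, Mauri, and Moraga~\cite[Theorem~1]{FMM} found the sharp bound $\lcm(\lambda,2)$, which does not involve the dimension; see also~\cite[Appendix~B]{ABB}. Coregularity $1$ and $2$ were treated in~\cite{FFMP}. Recent preprints prove the conjecture in characteristic $0$, together with bounds in terms of the coregularity~\cite{OAI,HLS}.

Far less is known in characteristic $p>0$. For surface pairs with standard coefficients and $p>42$, Bernasconi, Witaszek, and Xu~\cite{BWX} show that the index is prime to $p$, and at most $66$ in the klt case. Beyond dimension $3$, it is open whether $K_X+B$ is torsion in general. The proof in~\cite{FMM} does not transfer, as it needs dlt modifications, Mori fiber spaces, and Kawamata--Viehweg vanishing. Moreover, the index one cover may be inseparable.

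\subsection{Main Theorem}
Throughout, we write $\lambda'=\lcm(\lambda,2)$.

\begin{introthm}\label{thm:main}
Let $k$ be a perfect field of characteristic different from $2$. Every Calabi--Yau pair $(X,B)$ over $k$ of coregularity $0$ and Weil index $\lambda$ satisfies
\[
\lambda'(K_X+B)\sim 0.
\]
\end{introthm}

The bound is attained for every $\lambda$; see Example~\ref{ex:sharp}. The characteristic may divide $\lambda$. We assume neither that $K_X+B$ is torsion nor that the pair is log canonical. We deduce the case of characteristic $0$ by reduction modulo $p$, so the proof is independent of~\cite{FMM}.

\begin{introcor}\label{cor:split}
In Theorem~\ref{thm:main}, suppose that $k$ is algebraically closed of characteristic $p\geq 3$ and that $p\nmid\lambda$. Then the index is prime to $p$, and $(X,B)$ is globally $F$-split.
\end{introcor}

\subsection{Characteristic two}
In the remaining characteristic, the odd part of the index behaves as before, but the power of $2$ is unbounded.

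\begin{introthm}\label{thm:two}
Let $k$ be algebraically closed of characteristic $2$.
\begin{enumerate}
\item[(i)] If $(X,B)$ is a Calabi--Yau pair of coregularity $0$ and Weil index $\lambda$ with $K_X+B\sim_\qq 0$, then its index is $2^r\lambda$ for some $r\geq 0$.
\item[(ii)] For all $\lambda\geq 1$ and $n\geq 2$, there is a $\qq$-factorial log canonical Calabi--Yau pair of dimension $n$, coregularity $0$, Weil index $\lambda$, and index $2^{n-1}\lambda$.
\end{enumerate}
\end{introthm}

Thus a coregularity $0$ pair with reduced boundary can have index $2^{n-1}$ in characteristic $2$, while its index is $1$ or $2$ in every other characteristic. We do not know whether $2^{n-1}\lambda$ is the largest index in dimension $n$.

\subsection{Residues and birational automorphisms}
In characteristic $0$, the residues of a log pluricanonical form at two corners agree up to sign. This follows from Koll\'ar's $\pp^1$-link theorem~\cite[Theorem~4.40]{Kol}, whose proof uses the minimal model program. We compare the residues directly, in every positive characteristic.

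\begin{introthm}\label{thm:res}
Let $k$ be algebraically closed of characteristic $p>0$. Let $(X,B)$ be a Calabi--Yau pair of coregularity $0$ with $m(K_X+B)\sim 0$, and let $\omega$ generate $H^0(X,m(K_X+B))$. Then $(X,B)$ is log canonical, and the residues of $\omega$ at any two corners agree up to sign. If $m$ is even, they are equal, and every crepant birational automorphism of $(X,B)$ fixes $\omega$.
\end{introthm}

\subsection{Generalized pairs}
The theorem of~\cite{FMM} also allows a nef moduli part. Here our result is partial.

\begin{introthm}\label{thm:gen}
Let $k$ be algebraically closed of characteristic $p\geq 3$. Let $(X,B,\bM)$ be a generalized Calabi--Yau pair with a corner on a model $X'$ where $\bM$ descends. Suppose that $\lambda B$ is integral and $\lambda\bM_{X'}$ is Cartier.
\begin{enumerate}
\item[(i)] The divisor $\lambda(K_X+B+\bM_X)$ is torsion of order prime to $p$.
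\item[(ii)] If $\cO_{X'}(\lambda\bM_{X'})$ is the pull-back of an ample line bundle on a projective variety, then $\lambda'(K_X+B+\bM_X)\sim 0$.
\end{enumerate}
\end{introthm}

For an arbitrary nef moduli part, we do not bound the order in (i).

\subsection{Strategy of the proof of Theorem~\ref{thm:main}}
A corner defines a valuation $w$ with values in $\zz^n$, where $n=\dim X$. Fix an ample divisor $H$. The degrees and values of the sections of the divisors $aH+bK_X$ span a Newton--Okounkov cone in $\rr^{n+2}$~\cite{LM,KK}. The Cartier operator shows that each interior lattice point, after a shift by $K_X$, comes from a section. This is akin to Shokurov's saturation condition~\cite{Sho}. The use of the Cartier operator as a substitute for vanishing theorems is well established; see~\cite{BK,Sch}.

Suppose that a prime $\ell$ divides the ratio of the index to $\lambda$. If $\ell=p$, the resulting $p$-torsion class yields an operator that moves interior lattice points $p-1$ steps in a fixed direction, without leaving the cone. For $p\geq 3$, the first step is then again interior. Iterating, we contradict the boundedness of Newton--Okounkov bodies. The same operator shows that $K_X+B$ is torsion. This is done in \S\ref{sec:wild}.

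If $\ell\neq p$, we pass to a cyclic cover and compare residues at conjugate corners. This reduction is Koll\'ar's idea, presented for reduced boundaries in~\cite[\S5.3]{FMM}. To compare two corners, we take bases adapted to both valuations. They give a bijection between the two sets of values, which turns out to be linear and unimodular on an open cone. A Jacobian determinant then identifies the residues; see \S\ref{sec:res}. Related constructions are the concave transform~\cite{BC}, wall-crossing for Newton--Okounkov bodies~\cite{EH}, and valuatively independent bases~\cite{BL}.

\section{Notation}

Varieties are integral. We write $n=\dim X\geq 1$ and $K=k(X)$. For $b\in\zz$, a \emph{$b$-canonical form} is an element of the one-dimensional $K$-vector space $(\Omega^n_{K/k})^{\otimes b}$. A non-zero one has a divisor $\dv\sigma\sim bK_X$. Inequalities $\dv\sigma+D\geq 0$ are understood to hold for $\sigma=0$. Thus $m(K_X+B)\sim 0$ if and only if some $m$-canonical form has divisor $-mB$.

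A \emph{generalized Calabi--Yau pair} $(X,B,\bM)$ consists of a normal projective variety $X$, an effective $\qq$-divisor $B$, and a b-nef $\qq$-Cartier b-divisor $\bM$, such that $K_X+B+\bM_X$ is $\qq$-Cartier and numerically trivial. Calabi--Yau pairs are the case $\bM=0$.

\begin{definition}[Corner]\label{def:corner}
Let $\mu\colon X'\to X$ be a birational morphism from a normal projective variety on which $\bM$ descends, and write
\[
K_{X'}+B'+\bM_{X'}=\mu^*(K_X+B+\bM_X).
\]
A \emph{corner} is a smooth closed point $y\in X'$ near which $B'=\dv(x_1\cdots x_n)$ for a regular system of parameters $x_1,\dots,x_n$. The pair has \emph{coregularity $0$} if it has a corner on some such model.
\end{definition}

For log canonical pairs in characteristic $0$, this says that the dual complex has dimension $n-1$, as in~\cite{FMM}.

\section{Preliminaries}\label{sec:prelim}

This section sets up the valuations and cones used in the proofs. In \S\S\ref{sec:prelim}--\ref{sec:res}, the field $k$ is algebraically closed of characteristic $p>0$, and $X$ is a normal projective variety.

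\subsection{Valuations of maximal rank}
Order $\zz^n$ and $\qq^n$ lexicographically. A \emph{full valuation} is a surjective valuation $w\colon K^*\to\zz^n$ that is trivial on $k$. By Abhyankar's inequality, its residue field is $k$. If $w(f)\geq 0$, we write $f(w)\in k$ for the class of $f$.

Choose \emph{coordinates} for $w$, that is, functions $x_1,\dots,x_n$ whose values are the standard basis $e_1,\dots,e_n$. Let $q=p^e$. The monomials $x^\alpha$ with $\alpha\in\{0,\dots,q-1\}^n$ have distinct values modulo $q\zz^n$, and $[K:K^q]=q^n$. Hence every $f\in K$ has a unique expansion
\begin{equation}\label{eq:expansion}
f=\sum_\alpha f_\alpha^q\,x^\alpha,\qquad\text{and}\qquad w(f)=\min_\alpha\,(q\,w(f_\alpha)+\alpha).
\end{equation}
In particular, $\theta=d\log x_1\wedge\dots\wedge d\log x_n$ is non-zero. Differentiating~\eqref{eq:expansion} gives $d\log f=\sum_i c_i\,d\log x_i$, where $w(c_i)\geq 0$ and $c_i(w)$ is the $i$-th entry of $w(f)$ modulo $p$. Therefore, for $f_1,\dots,f_n\in K^*$,
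\begin{equation}\label{eq:jac}
d\log f_1\wedge\dots\wedge d\log f_n=J\theta,\quad w(J)\geq 0,\quad J(w)=\det(w(f_1),\dots,w(f_n)).
\end{equation}

For $\sigma=h\theta^b$, put $w(\sigma)=w(h)$. If $w(\sigma)=0$, put $\Res_w\sigma=h(w)\in k^*$. By~\eqref{eq:jac}, neither depends on the coordinates.

A smooth closed point of a model of $X$, with ordered regular parameters $x_1,\dots,x_n$, defines a full valuation: take the least exponent in the power series expansion. At a corner, $\Res_w$ is the iterated Poincar\'e residue.

\begin{lemma}\label{lem:corner}
Let $\omega$ be an $m$-canonical form, $m>0$, with $\dv\omega=-mB\leq 0$. Then $(X,B)$ has coregularity $0$ if and only if $w(\omega)=0$ for some full valuation $w$.
\end{lemma}

\begin{proof}
At a corner, $\omega/\theta^m$ is a unit, so $w(\omega)=0$.

The converse is needed only in \S\ref{sec:ex}. We use local uniformization of Abhyankar places~\cite[Theorem~1.1]{KnK}. For a full valuation $w$ and finitely many non-zero elements of its valuation ring, it gives a model on which $w$ is centered at a smooth closed point $y$, where these elements are units times monomials in regular parameters $t_1,\dots,t_n$.

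Apply it to the $x_i$, to $\omega/\theta^m$, and to generators of the ring of an affine neighborhood of the center of $w$ on $X$. The map to $X$ is then defined at $y$. After compactifying and normalizing its graph, we may assume that the model is projective and maps to $X$. The function $\omega/\theta^m$ has value $0$, so it is a unit at $y$. Since the $w(x_i)$ generate $\zz^n$, the matrix of exponents of the $x_i$ is unimodular. Hence $\theta$ is a unit times $d\log t_1\wedge\dots\wedge d\log t_n$, and $y$ is a corner.
\end{proof}

\subsection{The Cartier operator}
Let $C\colon\Omega^n_{K/k}\to\Omega^n_{K/k}$ be the Cartier operator; see~\cite[\S1.3]{BK}. It is additive, satisfies $C(f^p\eta)=fC(\eta)$, and preserves regularity at smooth points. In the notation of~\eqref{eq:expansion}, we have $C^e(f\theta)=f_0\theta$.

We extend $C^e$ to a map from $(qb+1)$-canonical forms to $(b+1)$-canonical forms by
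\[
C^e(\eta\,\xi^{qb})=C^e(\eta)\,\xi^b .
\]
This does not depend on the choice of $0\neq\xi\in\Omega^n_{K/k}$. Taking $\xi=\theta$, or a local generator of the canonical sheaf, we obtain the following properties.
\begin{enumerate}
\item[(C1)] For every full valuation $w$ and $\sigma\neq0$, we have $w(C^e\sigma)\geq w(\sigma)/q$. Equality holds if and only if $w(\sigma)\in q\zz^n$.
\item[(C2)] Let $D$ be an integral divisor. If $\dv\sigma+qD\geq 0$ on an open subset of $X$, then $\dv(C^e\sigma)+D\geq 0$ there.
\end{enumerate}

\subsection{The Newton--Okounkov cone}
Fix a very ample divisor $H$ and a full valuation $w$. For $a,b\in\zz$, let $R_{a,b}\simeq H^0(X,aH+bK_X)$ be the space of $b$-canonical forms $\sigma$ with $\dv\sigma+aH\geq 0$. For $0\neq\sigma\in R_{a,b}$, put
\[
\nu(\sigma)=(a,b,w(\sigma))\in\Lambda:=\zz\times\zz\times\zz^n.
\]
These vectors form a semigroup $\Gamma$. Let $\cC\subset\Lambda_\rr$ be the closed convex cone that it spans, and let $P$ be the set of lattice points in the interior of $\cC$. Set
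\[
\kappa=(0,-1,0).
\]
We identify $\zz^n$ with $0\times 0\times\zz^n$.

\begin{lemma}\label{lem:cone}
The following hold.
\begin{enumerate}
\item[(i)] The semigroup $\Gamma$ generates the group $\Lambda$. In particular, $P\neq\emptyset$.
\item[(ii)] The cone $\cC$ contains no non-zero vector of $\zz^n$.
\item[(iii)] If $\gamma\in P$, then $\gamma-\kappa\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For each $b$, we have $R_{a,b}\neq 0$ for all large $a$. Also, each $x_i$ is a quotient of two elements of some $R_{a,0}$.

(ii) We recall the usual counting argument; cf.~\cite{KK,LM}. Choose a very ample divisor $A$ with $A\geq\pm H$, $A\geq\pm\dv\theta$, and $A\geq-\dv x_i$ for all $i$. Let $0\neq\sigma\in R_{a,b}$ with $d=|a|+|b|>0$. Then $s=\sigma/\theta^b\in H^0(X,dA)$. Suppose that the $i$-th entry of $w(s)$ has absolute value $N>0$. The functions $s^jx^\alpha$ with
\[
0\leq j\leq t,\qquad 0\leq\alpha_i<N,\qquad 0\leq\alpha_l\leq dt\quad(l\neq i)
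\]
have distinct values and lie in $H^0(X,(ndt+N)A)$. There are at least $Nd^{n-1}t^n$ of them. Letting $t\to\infty$ gives $N\leq d\,n^nA^n/n!$. So an inequality $|u|\leq c(|a|+|b|)$ holds for all $(a,b,u)\in\cC$.

(iii) Choose finitely many $\gamma_i\in\Gamma$ that generate $\Lambda$ and span a cone with $\gamma$ in its interior. Then $N\gamma=\sum n_i\gamma_i$ for some positive integers $N$ and $n_i$. Each of the vectors $j\gamma-\kappa$ with $0\leq j<N$ is an integral combination of the $\gamma_i$. Adding multiples of $N\gamma$, we see that $j\gamma-\kappa\in\Gamma$ for all large $j$.

Write $\gamma=(a,b,v)$. For a large $q=p^e$, there is thus $\sigma\in R_{qa,qb+1}$ with $w(\sigma)=qv$. By (C2) and (C1), the form $C^e\sigma$ lies in $R_{a,b+1}$ and has value $v$.
\end{proof}

The Calabi--Yau condition enters through the next lemma.

\begin{lemma}\label{lem:kappa}
If $w$ is the valuation of a corner $y\in X'$ of a generalized Calabi--Yau pair $(X,B,\bM)$, then $\kappa\in\cC$.
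\end{lemma}

\begin{proof}
Take $K_{X'}=\dv\theta$. The $\qq$-Cartier divisor $N=-(K_{X'}+B')\equiv\bM_{X'}$ is nef, and it is zero near $y$. Let $A$ be an ample Cartier divisor on $X'$ whose support misses $y$. Choose $t\in K^*$ and $a\in\zz$ with $\dv t+aH\geq\mu_*A$ on $X$.

For each $j>0$, the divisor $jN+A$ is ample. So for some $i>0$ there is a function $s\in H^0(X',i(jN+A))$ that is a unit at $y$. Pushing forward to $X$, we get
\[
\dv(s\theta^{-ij})+i\mu_*A\geq ijB\geq 0.
\]
Thus $st^i\theta^{-ij}\in R_{ia,-ij}$, and $(a,-j,w(t))\in\cC$. Divide by $j$ and let $j\to\infty$.
\end{proof}

\section{Torsion of order $p$}\label{sec:wild}

This section controls the $p$-part of the index. The hypothesis $p\neq 2$ is used in the last step of the following proof.

\begin{proposition}\label{prop:wild}
Suppose that $p\geq 3$ and $\kappa\in\cC$. Let $f\in K^*$ satisfy one of the following conditions:
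\begin{enumerate}
\item[(a)] $df$ is regular on the smooth locus of $X$; or
\item[(b)] $w(f)=0$ and $\dv f=pT$ for an integral divisor $T$.
\end{enumerate}
Then $f\in K^p$.
\end{proposition}

\begin{proof}
Assume that $f\notin K^p$. For a $(pb+1)$-canonical form $\sigma$, define
\[
\Phi_f(\sigma)=\sum_{j=0}^{p-1}f^{p-1-j}\,C(f^j\sigma)^p .
\]
This is the image of
\[
\sum_{j=0}^{p-1}f^{p-1-j}\otimes f^j=(f\otimes 1-1\otimes f)^{p-1}\in K\otimes_{K^p}K
\]
under the map $g_1\otimes g_2\mapsto g_1C(g_2\sigma)^p$. Consequently,
\begin{equation}\label{eq:invariance}
\Phi_{f-h^p}=\Phi_f\qquad\text{for all }h\in K.
\end{equation}
Put $\Psi=\Phi_f$ in case (a), and $\Psi=f^{1-p}\Phi_f$ in case (b).

\smallskip
\emph{Step 1: $\Psi$ maps $R_{pa,pb+1}$ to $R_{pa,pb+p}$.}
Let $\sigma\in R_{pa,pb+1}$. In case (b), property (C2) gives $\dv C(f^j\sigma)+aH-jT\geq 0$. So every summand $f^{-j}C(f^j\sigma)^p$ of $\Psi(\sigma)$ lies in $R_{pa,pb+p}$.

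In case (a), we work in the local ring $\cO$ of a smooth closed point, with parameters $t_1,\dots,t_n$. The monomials $t^\alpha$ with $\alpha\in\{0,\dots,p-1\}^n$ form a basis of $\cO$ over $\cO^p$. Write $f=\sum h_\alpha^pt^\alpha$ with $h_\alpha\in K$. Since $\partial f/\partial t_i=\sum\alpha_ih_\alpha^pt^{\alpha-e_i}$ is regular for all $i$, we have $h_\alpha\in\cO$ for $\alpha\neq 0$. By~\eqref{eq:invariance}, we may replace $f$ by the regular function $f-h_0^p$. The claim now follows from (C2).

\smallskip
\emph{Step 2: the effect of $\Psi$ on values.}
By~\eqref{eq:expansion}, we can write $f=h^p+g$ with $u:=w(g)\notin p\zz^n$. We claim that
\begin{equation}\label{eq:shift}
w(\sigma)\in p\zz^n+\zz u\quad\Longrightarrow\quad w(\Psi(\sigma))=w(\sigma)+(p-1)u .
\end{equation}
By (C1), the $j$-th summand of $\Phi_g(\sigma)$ has value at least $w(\sigma)+(p-1)u$, with equality if and only if $w(\sigma)+ju\in p\zz^n$. This happens for exactly one $j\in\{0,\dots,p-1\}$. Since $\Phi_f=\Phi_g$, and $w(f)=0$ in case (b), the claim follows.

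\smallskip
\emph{Step 3: the contradiction.}
Choose $\gamma=(a,b,v)\in P$ and put $\gamma_j=p\gamma+ju$. We have $\gamma_0\in P$, while $\gamma_j/j$ tends to $u$, which is not in $\cC$ by Lemma~\ref{lem:cone}(ii). So there is $j\geq 0$ with $\gamma_j\in P$ and $\gamma_{j+1}\notin P$.

Lemma~\ref{lem:cone}(iii) gives $\sigma\in R_{pa,pb+1}$ with $\nu(\sigma)=\gamma_j-\kappa$. By Steps 1 and 2,
\[
\nu(\Psi(\sigma))=\gamma_{j+p-1}-p\kappa .
\]
As $\kappa\in\cC$, it follows that $\gamma_{j+p-1}\in\cC$. Since $p\geq 3$, the point $\gamma_{j+1}$ lies strictly between the interior point $\gamma_j$ and the point $\gamma_{j+p-1}$ of $\cC$. Hence $\gamma_{j+1}\in P$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:torsion}
If $p\geq 3$ and $\kappa\in\cC$, then every numerically trivial line bundle on $X$ is torsion.
\end{corollary}

\begin{proof}
Since $X$ is normal and projective, $A=(\Pic^0_X)_{\rm red}$ is an abelian variety, and every numerically trivial line bundle has a power in $A(k)$; see~\cite[\S\S5--6]{Kle}. Suppose that $A\neq 0$. Then $A$ contains $\zz/p\zz$ if its $p$-rank is positive, and $\alpha_p$ otherwise.

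In the first case, take a Cartier divisor $T$ of order $p$ whose support misses the center of $w$. Writing $pT=\dv f$, we have $w(f)=0$ and $f\notin K^p$. This contradicts Proposition~\ref{prop:wild}(b).

In the second case, we use the identifications
\[
\operatorname{Hom}(\alpha_p,\Pic_X)\simeq H^1_{\rm fppf}(X,\alpha_p)\simeq\ker\bigl(F\colon H^1(X,\cO_X)\to H^1(X,\cO_X)\bigr);
\]
see~\cite[III.4]{Mil}. Represent a non-zero class in the kernel by a \v{C}ech cocycle $(h_{ij})$, with $h_{ij}^p=f_i-f_j$ and the $f_i$ regular. The $df_i$ glue to a regular form. By Proposition~\ref{prop:wild}(a), we have $f_i=h_i^p$, and $h_i$ is regular by normality. Then $h_{ij}=h_i-h_j$, a contradiction.
\end{proof}

\section{Residues at corners}\label{sec:res}

This section proves Theorem~\ref{thm:res}, and $p=2$ is allowed. Fix an $m$-canonical form $\omega$, with $m>0$, and a full valuation $w$ such that
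\[
\dv\omega\leq 0\qquad\text{and}\qquad w(\omega)=0.
\]
Then $\omega^{-1}\in R_{0,-m}$ and $\nu(\omega^{-1})=m\kappa$. Hence $P+\kappa\subset P$, and Lemma~\ref{lem:cone}(iii) gives $P\subset\Gamma$.

\subsection{Comparing two valuations}
Let $w'$ be another full valuation. For $\gamma=(a,b,v)\in\Gamma$, define
\[
\beta(\gamma)=\max\{w'(\sigma)\mid\sigma\in R_{a,b},\ w(\sigma)=v\}\in\zz^n.
\]
The maximum exists because $R_{a,b}$ is finite-dimensional. Multiplying sections shows that $\beta$ is \emph{superadditive}: $\beta(\gamma_1+\gamma_2)\geq\beta(\gamma_1)+\beta(\gamma_2)$.

\begin{lemma}\label{lem:homog}
We have $w'(\omega)\geq 0$. If $w'(\omega)=0$, then $\beta$ is homogeneous on $P$, that is, $\beta(j\gamma)=j\beta(\gamma)$ for all $\gamma\in P$ and $j\geq 1$.
\end{lemma}

\begin{proof}
Let $\gamma\in P$. If $\nu(\sigma)=p\gamma+(p-1)\kappa$, then $\nu(C\sigma)=\gamma$ and $w'(C\sigma)\geq w'(\sigma)/p$. Together with superadditivity, this gives
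\begin{equation}\label{eq:beta}
p\beta(\gamma)\geq\beta(p\gamma+(p-1)\kappa)\geq(p-1)\beta(\gamma)+\beta(\gamma+(p-1)\kappa).
\end{equation}
So the sequence $b_j=\beta(\gamma+j(p-1)\kappa)$ is non-increasing. Multiplication by $\omega^{1-p}$ shows that $b_m\geq b_0-(p-1)w'(\omega)$. Hence $w'(\omega)\geq 0$.

If $w'(\omega)=0$, then $b_1=b_0$. Applied to $p\gamma$, this turns the first inequality of~\eqref{eq:beta} into $p\beta(\gamma)\geq\beta(p\gamma)$. For $q=p^e>j$, we deduce that
\[
q\beta(\gamma)\geq\beta(q\gamma)\geq\beta(j\gamma)+(q-j)\beta(\gamma).
\]
Thus $\beta(j\gamma)\leq j\beta(\gamma)$. The reverse inequality is superadditivity.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $U\subset\rr^d$ be a non-empty open convex cone, and let $\beta\colon U\cap\zz^d\to\zz^n$ be superadditive and homogeneous. Then, on some non-empty open convex subcone, $\beta$ agrees with a homomorphism $\zz^d\to\zz^n$.
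\end{lemma}

\begin{proof}
The first entry of $\beta$ is superadditive. On a cone where it is linear, the vector of the remaining entries is superadditive. By induction, we may assume that $n=1$.

We construct linearly independent $\gamma_1,\dots,\gamma_d\in U\cap\zz^d$ with $\beta(\sum\gamma_i)=\sum\beta(\gamma_i)$. Choose $\gamma_1\neq0$ arbitrarily. Suppose that $\gamma_1,\dots,\gamma_r$ have this property, with $r<d$. Let $\gamma$ be their sum, and let $e$ be a lattice vector outside their span. For large $j$, the integers $\beta(j\gamma+e)-j\beta(\gamma)$ are defined and non-decreasing. They are bounded above, since
\[
\beta(j\gamma+e)+\beta(j_0\gamma-e)\leq(j+j_0)\beta(\gamma)
\]
for a fixed large $j_0$. So they are eventually constant, and we may take $\gamma_{r+1}=j\gamma+e$ for large $j$.

Given positive integers $n_i$, choose $N>\max n_i$. Then
\[
N\sum\beta(\gamma_i)=\beta\Bigl(N\sum\gamma_i\Bigr)\geq\beta\Bigl(\sum n_i\gamma_i\Bigr)+\sum(N-n_i)\beta(\gamma_i).
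\]
Hence $\beta(\sum n_i\gamma_i)=\sum n_i\beta(\gamma_i)$. By homogeneity, $\beta$ agrees with a linear form on the open cone spanned by the $\gamma_i$. This form is integral, because the lattice points of an open cone generate $\zz^d$.
\end{proof}

\subsection{Equality of residues}

\begin{theorem}\label{thm:sign}
If $w'(\omega)=0$, then $\Res_{w'}\omega=\varepsilon^m\Res_w\omega$ for some $\varepsilon\in\{1,-1\}$.
\end{theorem}

\begin{proof}
Let $\Gamma'$, $\cC'$, and $P'$ be the objects attached to $w'$. Call $0\neq\sigma\in R_{a,b}$ \emph{extremal} if $w'(\sigma)=\beta(\nu(\sigma))$.

\smallskip
\emph{Step 1: adapted bases.}
Both valuations have residue field $k$, so each defines a complete flag in $R_{a,b}$. Two complete flags are split by a common basis. Hence $R_{a,b}$ has a basis $(\tau_i)$ such that the $w(\tau_i)$ are distinct and the $w'(\tau_i)$ are distinct.

Let $\sigma=\sum c_j\tau_j$ have $w(\sigma)=w(\tau_i)$. Then $c_i\neq 0$, so $w'(\sigma)\leq w'(\tau_i)$. Thus $\tau_i$ is extremal. If $\sigma$ is extremal too, then $(\sigma/\tau_i)(w)=c_i=(\sigma/\tau_i)(w')$. We draw two conclusions.
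\begin{enumerate}
\item[(E1)] If $\sigma,\tau$ are extremal and $\nu(\sigma)=\nu(\tau)$, then $(\sigma/\tau)(w)=(\sigma/\tau)(w')$.
\item[(E2)] The map $\varphi(a,b,v)=(a,b,\beta(a,b,v))$ is a bijection $\Gamma\to\Gamma'$. Its inverse is the analogous map with $w$ and $w'$ exchanged.
\end{enumerate}

\emph{Step 2: unimodularity.}
By Lemmas~\ref{lem:homog} and~\ref{lem:linear}, there are a non-empty open convex cone $U\subset\cC$ and a homomorphism $L\colon\Lambda\to\Lambda$ with $\varphi=L$ on $U\cap\Lambda$. Since $\varphi$ is injective, so is $L$. Thus $L(U)$ is an open cone contained in $\cC'$.

Let $\gamma'$ be a lattice point of $L(U)$, so that $\gamma'\in P'$. Write $j\gamma'=L(\gamma)$ with $j\geq1$ and $\gamma\in U\cap\Lambda$. By (E2) and Lemma~\ref{lem:homog}, the map $\varphi^{-1}$ is homogeneous on $P'$. Hence $\gamma=j\varphi^{-1}(\gamma')$, and $\gamma'\in L(\Lambda)$. These points generate $\Lambda$, so $L$ is an automorphism. As it preserves the first two coordinates, it restricts to an automorphism of $\zz^n$.

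\smallskip
\emph{Step 3: the Jacobian.}
Choose a lattice point $\gamma_0=(a,b,v)\in U$ such that $\gamma_i=\gamma_0+e_i\in U$ for $i=1,\dots,n$. Take extremal $\sigma_0,\dots,\sigma_n\in R_{a,b}$ with $\nu(\sigma_i)=\gamma_i$, and put
\[
\Pi=\sigma_0\cdots\sigma_n,\qquad\eta=d\log(\sigma_1/\sigma_0)\wedge\dots\wedge d\log(\sigma_n/\sigma_0).
\]
By Step 2, the values of the functions $\sigma_i/\sigma_0$ form a basis of $\zz^n$ for $w'$ as well as for $w$. By~\eqref{eq:jac},
\[
w(\eta)=w'(\eta)=0,\qquad\Res_w\eta=1,\qquad\Res_{w'}\eta=\varepsilon\in\{1,-1\}.
\]

Near a smooth point of $X$, trivialize $aH+bK_X$, so that the $\sigma_i$ become regular functions $s_i$. The form
\[
s_0\cdots s_n\,\eta=\sum_{i=0}^n(-1)^is_i\,ds_0\wedge\dots\wedge\widehat{ds_i}\wedge\dots\wedge ds_n
\]
is regular. Hence $\Pi\eta\in R_{(n+1)a,(n+1)b+1}$. Therefore both $\Pi^m$ and $(\Pi\eta)^m\omega^{-1}$ lie in $R_{m(n+1)a,\,m(n+1)b}$. Both have $\nu=m\sum\gamma_i$, which lies in $U$, and both have $w'$-value
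\[
m\sum\beta(\gamma_i)=\beta\Bigl(m\sum\gamma_i\Bigr).
\]
So both are extremal. By (E1), their quotient $\eta^m/\omega$ takes the same value at $w$ and at $w'$. This is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Let $w$ be the valuation of a corner. Let $E$ be a prime divisor on a normal model of $X$. Take for $w'$ the valuation of a general point of $E$, with $x_1$ an equation of $E$. The first entry of $w'(\omega)$ is $m$ times the log discrepancy of $E$. It is non-negative by Lemma~\ref{lem:homog}, so $(X,B)$ is log canonical.

The assertions on residues are Theorem~\ref{thm:sign}. If $g$ is a crepant birational automorphism, then $g^*\omega=c\,\omega$ with $c\in k^*$. The valuation $w'=w\circ g^*$ has $w'(\omega)=0$ and $\Res_{w'}\omega=c\Res_w\omega$. Hence $c=1$ when $m$ is even.
\end{proof}

\section{Index of Calabi--Yau pairs}

We now combine the two previous sections.

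\begin{proposition}\label{prop:index}
Let $k$ be algebraically closed of characteristic $p>0$. Let $(X,B)$ be a Calabi--Yau pair of coregularity $0$, Weil index $\lambda$, and finite index $m$. If a prime $\ell$ divides $m/\lambda$, then $\ell=2$. If moreover $p\neq 2$, then $m/2$ is odd.
\end{proposition}

\begin{proof}
Let $w$ be the valuation of a corner, and take $K_X=\dv\theta$. Let $\omega=f\theta^m$ have divisor $-mB$. Then $w(f)=0$, and we scale $\omega$ so that $f(w)=1$. Put $d=m/\ell$. Since $\lambda$ divides $d$, the divisor $T=-d(K_X+B)$ is integral, and $\dv f=\ell T$. By the minimality of $m$, the function $f$ is not an $\ell$-th power.

If $\ell=p$, then Proposition~\ref{prop:wild}(b) and Lemma~\ref{lem:kappa} force $p=2$.

Suppose that $\ell\neq p$. Let $\pi\colon Y\to X$ be the normalization of $X$ in $K(z)$, where $z^\ell=f$. This cyclic cover of degree $\ell$ is \'etale in codimension $1$. The $d$-canonical form $\omega_Y=z\theta^d$ satisfies $\omega_Y^\ell=\pi^*\omega$, so $\dv\omega_Y\leq 0$.

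At any extension of $w$ to $K(z)$, the class of $z$ is an $\ell$-th root of unity. By Galois conjugation, every root occurs. So there are $\ell$ distinct extensions, and each has value group $\zz^n$ by the fundamental inequality. They are full valuations with coordinates $x_1,\dots,x_n$. The form $\omega_Y$ has value $0$ at all of them, and its residues are the $\ell$-th roots of unity. By Theorem~\ref{thm:sign} on $Y$, each of these roots is $1$ or $(-1)^d$. Hence $\ell=2$ and $d$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An effective numerically trivial $\qq$-Cartier divisor on a projective variety is zero. So it suffices to show that $H^0(X,\lambda'(K_X+B))\neq 0$. As $k$ is perfect, $X_{\bar k}$ is a disjoint union of conjugate normal varieties, each of which has a corner. Thus we may assume that $k$ is algebraically closed.

Suppose that $k$ has characteristic $p\geq 3$. By Lemma~\ref{lem:kappa} and Corollary~\ref{cor:torsion}, the index $m$ is finite. By Proposition~\ref{prop:index}, either $m=\lambda$, or $m=2\lambda$ with $\lambda$ odd. In both cases, $m$ divides $\lambda'$.

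Suppose that $k$ has characteristic $0$. Spread out $X$, $B$, and a corner over a finitely generated subring $A\subset k$ containing $1/2$. Some multiple of $K_X+B$ is an algebraically trivial Cartier divisor, and this property spreads out too. After localizing $A$, the closed fibers $(X_s,B_s)$ are Calabi--Yau pairs of coregularity $0$ and Weil index $\lambda$. After localizing again, the spread of $\cO_X(\lambda'(K_X+B))$ is flat and restricts to $\cO_{X_s}(\lambda'(K_{X_s}+B_s))$, and the dimension of the space of sections is the same on all fibers. The closed fibers are defined over finite fields of odd characteristic, so this dimension is positive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:split}]
The first claim is immediate. The second follows by the usual criterion for a splitting~\cite[\S1.3]{BK}. Choose $q=p^e\equiv 1\pmod{\lambda'}$ with $e>0$, and a $(q-1)$-canonical form $\omega$ with divisor $(1-q)B$. By (C2), the rule $f\mapsto C^e(f\omega^{-1})$ defines a map $F^e_*\cO_X((q-1)B)\to\cO_X$. By (C1) at a corner, it sends $1$ to a non-zero constant.
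\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
(i) The integral divisor $T=\lambda(K_X+B+\bM_X)$ is torsion by Lemma~\ref{lem:kappa} and Corollary~\ref{cor:torsion}. Take $K_{X'}=\dv\theta$, and move $\lambda\bM_{X'}$ in its linear equivalence class away from the corner $y$. Then $\mu^*T$ is zero near $y$. If $T$ has order $pd$, write $pdT=\dv f$. The function $f$ is a unit at $y$, so $f\in K^p$ by Proposition~\ref{prop:wild}(b). Hence $dT\sim 0$, a contradiction.

(ii) For every large $i$, choose $G_i\in|i\lambda\bM_{X'}|$ missing $y$, and put $B_i=B+\frac1{i\lambda}\mu_*G_i$. Then $(X,B_i)$ is a Calabi--Yau pair with corner $y$, and its Weil index divides $i\lambda$. Theorem~\ref{thm:main} gives
\[
i\lambda'(K_X+B+\bM_X)\sim i\lambda'(K_X+B_i)\sim 0.
\]
Now use two consecutive values of $i$.
\end{proof}

\section{Examples}\label{sec:ex}

The examples below show that neither the bound nor the hypothesis on the characteristic in Theorem~\ref{thm:main} can be improved. The field $k$ is algebraically closed.

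\begin{example}\label{ex:sharp}
Suppose that the characteristic is not $2$. We use an example of Koll\'ar and Xu recalled in~\cite{FMM}. Divide $(\pp^1)^3$, with its toric boundary, by the involution inverting all three coordinates. The involution has finitely many fixed points, none on the boundary, and it changes the sign of $\theta$. The quotient therefore has reduced boundary, coregularity $0$, and index $2$. Its product with
\[
\bigl(\pp^1,\ \{0\}+\tfrac1\lambda\{1\}+\tfrac{\lambda-1}{\lambda}\{\infty\}\bigr)
\]
has coregularity $0$, Weil index $\lambda$, and index $\lambda'$.
\end{example}

From now on, $k$ has characteristic $2$.

\begin{example}\label{ex:surface}
Let $S$ be the projective toric surface with torus coordinates $(u,s)$ and rays $\pm(0,1)$, $\pm(2,1)$. It is $\qq$-factorial. Let $D_\pm$ be the divisors of the rays $\pm(0,1)$. Put
\[
v=s^2/u,\qquad c=\lfloor\lambda/2\rfloor,\qquad\delta=2c+1-\lambda\in\{0,1\},
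\]
and consider the $2\lambda$-canonical form
\[
\omega=\frac{u^\lambda v^\delta}{(1+u)^{2\lambda}(1+v)^{2c}}\,(d\log u\wedge d\log s)^{2\lambda}.
\]
The characters $u$ and $v$ are primitive, so $1+u$ and $1+v$ define reduced irreducible curves in the torus. Let $C_u$ and $C_v$ be their closures. The orders of $(u,v)$ are $(0,\pm2)$ along $D_\pm$, and $(\pm2,0)$ along the other two toric divisors. Hence $\dv\omega=-2\lambda B_S$, where
\[
B_S=C_u+\frac c\lambda\,C_v+\Bigl(1-\frac\delta\lambda\Bigr)D_++\frac1\lambda\,D_-.
\]
So $(S,B_S)$ is a Calabi--Yau pair of Weil index $\lambda$. Since $\lambda-\delta$ is odd, $u^\lambda v^\delta=u^{\lambda-\delta}s^{2\delta}$ is not a square. Thus $\omega$ is not the square of a $\lambda$-canonical form, and the index is $2\lambda$.

The Poincar\'e residue of $\omega$ along $C_u$ is $s^{2\delta}(1+s)^{-4c}(d\log s)^{2\lambda}$. It has a pole of order $2\lambda$ at $s=0$ if $\lambda$ is odd, and at $s=1$ if $\lambda$ is even. The flag formed by $C_u$ and this point defines a full valuation $w$ with $w(\omega)=0$. By Lemma~\ref{lem:corner}, the pair has coregularity $0$.
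\end{example}

The next construction embeds a given pair as an inseparable double section of a $\pp^1$-bundle. Such sections are a classical source of counterexamples~\cite{Ray}; Tanaka~\cite{Tan} uses them to construct log Fano pairs.

\begin{proposition}\label{prop:double}
Let $(S,B_S)$ be a $\qq$-factorial Calabi--Yau pair of dimension $n\geq 2$, coregularity $0$, Weil index $\lambda$, and even index $m$. Then there is a $\qq$-factorial Calabi--Yau pair $(X,B)$ of dimension $n+1$, coregularity $0$, Weil index $\lambda$, and index $2m$.
\end{proposition}

\begin{proof}
\emph{Step 1: the base.}
Let $K=k(S)$. Let $\omega_S=g\xi^m$ have divisor $-mB_S$, where $g\in K$ and $\xi\in\Omega^n_{K/k}$. Since $m$ is even and minimal, $g$ is not a square, so $dg\neq 0$.

Choose $y_2\in K$ of order $1$ along every component of $B_S$. We may assume that $dg\wedge dy_2\neq 0$. Indeed, otherwise we replace $y_2$ by $y_2+y_2^{2j}y$, where $dg\wedge dy\neq 0$ and $j$ is large. Complete to a $2$-basis $g,y_2,\dots,y_n$ of $K$, and put
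\[
K_0=K^2(y_2,\dots,y_n),\qquad f=g^2.
\]
Then $K=K_0(g)$ has degree $2$ over $K_0$, and $f,y_2,\dots,y_n$ is a $2$-basis of $K_0$.

The sheaf $\cO_S\cap K_0$ defines a normal projective variety $Z$ with a purely inseparable morphism $\pi\colon S\to Z$ of degree $2$. Squaring local equations shows that $Z$ is $\qq$-factorial. Along each component of $B_S$, the function $y_2\in K_0$ is a uniformizer. Hence $B_S=\pi^*B_Z$ for a divisor $B_Z$ with the same coefficients.

\smallskip
\emph{Step 2: the total space.}
Let $Z^\circ\subset Z$ be a smooth open subset, with complement of codimension at least $2$, such that $S^\circ=\pi^{-1}(Z^\circ)$ is smooth. On an open cover of $Z^\circ$, the sheaf $\pi_*\cO_S$ has bases $1,g_i$. Write $g_i=a_ig+b_i$ with $a_i,b_i\in K_0$. Let $z$ be a new variable and put $z_i=a_iz+b_i$. The $z_i$ are related by the same affine transformations as the $g_i$. So they are fiber coordinates of a $\pp^1$-bundle $\rho\colon X^\circ\to Z^\circ$ with function field $K_0(z)$. Setting $z_i=g_i$ embeds $S^\circ$ in $X^\circ$ as the divisor with local equation
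\[
z_i^2+g_i^2=a_i^2t,\qquad\text{where }t=z^2+f.
\]

To compactify, let $G$ be the Weil divisor on $Z$ with local equations $a_i$ on $Z^\circ$. Choose $r>0$ such that $rG$ is Cartier, with local equations $c_j$. Let $W\to Z$ be the $\pp^1$-bundle with fiber coordinates $c_j^2t^r$, and let $X$ be the normalization of $W$ in $K_0(z)$. Over $Z^\circ$, the function $c_j^2t^r$ is a unit times a monic polynomial in $z_i$. Hence $X^\circ$ is finite over $W|_{Z^\circ}$, and so it is the preimage of $Z^\circ$ in $X$. Its complement has codimension at least $2$, since $X\to W$ is finite.

The class group of $X$ is thus generated by divisors coming from $Z$ and by the section $\{z=\infty\}$. A multiple of the latter is the pull-back of the section at infinity of $W$. So $X$ is a $\qq$-factorial projective variety.

\smallskip
\emph{Step 3: the boundary.}
Put $\eta_S=dg\wedge dy_2\wedge\dots\wedge dy_n$ and write $\omega_S=h\eta_S^m$. Since $m$ is even, $h\in gK^2$. Hence $h\notin K_0$, while $h^2\in K_0$. On $X$, define
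\[
\eta=\frac{dt}t\wedge dz\wedge dy_2\wedge\dots\wedge dy_n,\qquad\omega=h^2\eta^{2m}.
\]
As $dt=df$, the form $\eta$ is the product of $dz/(z^2+f)$ with a non-zero form of top degree on $Z$. So on $X^\circ$ we have $\dv\omega=-2mS^\circ+\rho^*V$ for a divisor $V$ on $Z^\circ$.

The Poincar\'e residue of $\eta$ along $S^\circ$ is $\eta_S$, so that of $\omega$ is $\omega_S^2$. By adjunction, $\pi^*V=-2mB_S$, whence $V=-2mB_Z$. Therefore $\dv\omega=-2mB$ on $X$, where $B$ is the closure of $S^\circ+\rho^*B_Z$. This is a Calabi--Yau pair of Weil index $\lambda$.

Let $w_S$ be a full valuation of $K$ with $w_S(\omega_S)=0$. Compose the order of vanishing along $S^\circ$ with $w_S$. The result is a full valuation $w$ of $k(X)$, whose coordinates are $t$ and lifts of coordinates for $w_S$. The residue computation shows that $w(\omega)=0$. By Lemma~\ref{lem:corner}, the pair has coregularity $0$.

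\smallskip
\emph{Step 4: the index.}
The index of $(X,B)$ divides $2m$. By adjunction to $S^\circ$, it is a multiple of $m$. If it were $m$, then $\omega$ would be the square of an $m$-canonical form. The element $h^2\in K_0$ would then be a square in $K_0(z)$, hence in $K_0$. This contradicts $h\notin K_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Part (i) is the case $p=2$ of Proposition~\ref{prop:index}. For (ii), start from Example~\ref{ex:surface} and apply Proposition~\ref{prop:double} $n-2$ times. The resulting pair is log canonical by Theorem~\ref{thm:res}.
\end{proof}

\end{document}
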